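% Claude. Autonomous unpublished manuscript
\input amstex
\documentstyle{amsppt}
\magnification=\magstep1 \NoRunningHeads

\topmatter

\title Spectral multiplicities and pairwise independent joinings
\endtitle

\abstract
Every pairwise independent self-joining of a mixing transformation is the product measure, provided that the transformation has no Lebesgue component of infinite multiplicity or has polynomial complexity. This covers all mixing transformations of finite spectral multiplicity and all mixing smooth flows on compact manifolds with polynomial divergence of orbits.
\endabstract

\NoBlackBoxes
\endtopmatter
\document

\head 0. Introduction
\endhead

Let $T$ be an invertible measure preserving transformation of a standard probability space $(X,\goth B,\mu)$, and let $U_Tf:=f\circ T$ be its Koopman operator in $L^2(X,\mu)$.
A {\it joining} of transformations $T_1,\dots,T_n$ is a $(T_1\times\cdots\times T_n)$-invariant probability with the given marginals $\mu_1,\dots,\mu_n$.
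It is {\it pairwise independent} if all its two-dimensional marginals are product measures.
The transformation $T$ is {\it pairwise independently determined} (PID) if, for each $n$, the only pairwise independent joining of $n$ copies of $T$ is $\mu^n$.
A central question of the theory of joinings goes back to del Junco and Rudolph \cite{dJR}:
$$
\text{\it is every weakly mixing transformation of zero entropy PID?}\tag0-1
$$
A mixing PID transformation is mixing of all orders, so \thetag{0-1} is closely tied to Rokhlin's problem on multiple mixing.
That problem was recently settled in \cite{OA1}: {\it every mixing transformation is mixing of all orders}.
However, multiple mixing concerns only the joinings which are limits of off-diagonal measures.
To the best of our knowledge, \thetag{0-1} is open even for mixing $T$.

The PID property is known for horocycle flows \cite{Ra} and some other flows with Ratner's shearing property (see, e.g., \cite{FK}), for mixing transformations of finite rank \cite{Ry1} and, by Host's theorem \cite{Ho}, for weakly mixing transformations with singular spectrum.
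Host's criterion gives no information once the spectrum has a Lebesgue component, however small its multiplicity.
A great variety of spectral multiplicities is known to occur (see \cite{DaR}, \cite{Da}), and simple Lebesgue spectrum is now among the examples \cite{OA2}.
This leads to a spectral form of \thetag{0-1}:
$$
\text{\it does finite spectral multiplicity force the PID property?}\tag0-2
$$

In this paper we answer \thetag{0-2} affirmatively for mixing transformations.
We also answer \thetag{0-1} for mixing transformations of polynomial complexity, whatever their spectrum is.

Denote by $m_T(z)$, $z\in\Bbb T$, the multiplicity function of the absolutely continuous part of $U_T$; it equals $0$ where this part is absent.
Then $T$ has a {\it countable Lebesgue component} if and only if $m_T=\infty$ Lebesgue almost everywhere.

Given a bounded real function $f$ on $X$, a finite set $F\subset\Bbb Z$ and $\epsilon>0$, let $K_f(F,\epsilon)$ be the least number of disjoint measurable sets which cover $X$ up to a set of measure at most $\epsilon$ and are such that
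$$
\frac1{\#F}\sum_{n\in F}|f(T^nx)-f(T^nx')|\le\epsilon
$$
whenever $x$ and $x'$ belong to the same set.
We say that $f$ has {\it polynomial complexity} if for each $\epsilon>0$ there are $d>0$ and finite sets $F_j$ with $\#F_j\to\infty$ and $K_f(F_j,\epsilon)\le(\#F_j)^d$.
We will deal with the following two conditions on $T$:
\roster
\item"(A)" $T$ has no countable Lebesgue component;
\item"(B)" the functions of polynomial complexity span a dense subspace of $L^2(X,\mu)$.
\endroster
Condition (A) holds if the spectrum is singular or of finite multiplicity.
Condition (B) holds if the lower slow entropy of Katok and Thouvenot \cite{KT} at the polynomial scale is finite: take indicators for $f$ and intervals for $F_j$.

For a joining $\lambda$, let $\lambda_{ij}$ denote its marginal on the $i$-th and $j$-th coordinates.

\proclaim{Theorem 0.1}
Let $T_1$ and $T_2$ be ergodic and let $T_3$ be mixing.
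Let $\lambda$ be a joining of $T_1,T_2,T_3$ such that
$$
\lambda_{13}=\mu_1\times\mu_3\quad\text{and}\quad\lambda_{23}=\mu_2\times\mu_3.\tag0-3
$$
If $T_1$ satisfies \rom{(A)} or \rom{(B)} then $\lambda=\lambda_{12}\times\mu_3$.
\endproclaim

Note that $\lambda_{12}$ is arbitrary, and that $T_2$ and $T_3$ are subject to no spectral or entropy restrictions.
For instance, if $T_1$ and $T_2$ are as in the theorem and both are disjoint from a mixing transformation, then every joining of $T_1$ and $T_2$ is disjoint from it.

\proclaim{Corollary 0.2}
Consider $n$ mixing transformations of which all but at most two satisfy \rom{(A)} or \rom{(B)}.
Then their only pairwise independent joining is the product measure.
In particular, every mixing transformation of finite spectral multiplicity or of finite polynomial slow entropy is PID.
\endproclaim

Hence for these transformations 2-fold simplicity implies simplicity of all orders in the sense of \cite{dJR}.

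\proclaim{Corollary 0.3}
Let $(\varphi_t)$ be a $C^1$ flow on a compact manifold such that $\|D\varphi_t\|\le C(1+|t|)^k$ for some $C$ and $k$.
If the flow is mixing with respect to an invariant probability then it is PID.
This applies to every mixing $C^1$ time change of a unipotent flow on a compact homogeneous space, of a nilflow or of a linear flow on a torus.
\endproclaim

Mixing time changes of linear flows and of nilflows were constructed in \cite{Fa} and \cite{AFRU}.
No Diophantine condition and no shearing property is required in Corollary~0.3.

We use the preprint \cite{OA1} only to pass from mixing to mixing of all orders.
If ``mixing'' is read as ``mixing of all orders'' then no statement of this paper depends on it.

The idea of the proof is as follows.
If the conclusion of Theorem~0.1 fails then some product $f\otimes g\otimes h$ with $\int h\,d\mu_3=0$ has a non-zero integral.
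On average, the same is true if $f$, $g$, $h$ are replaced with products of $r$ of their translates.
By multiple mixing, these products of translates of $h$ are almost orthogonal.
An inequality from Section~1 transfers this to the first coordinate: the products of translates of $f$ cannot be approximated by a subspace of small dimension.
Since $r$ is arbitrary, neither (A) nor (B) can hold.
Independence as a source of $L^2$ bounds on triple correlations is the starting point of \cite{Ho}.
Multiple mixing was used to derive the PID property, for systems with 2-fold minimal self-joinings, in \cite{Ry2}.
The main new tool here is Lemma~1.1.

We do not settle \thetag{0-1} in full.
The argument covers neither the weakly mixing transformations which are not mixing, nor the zero entropy transformations which violate both (A) and (B).
Remark~5.1 explains what stands in the way.

\head 1. An inequality for joinings
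\endhead

Until the end of Section~4, $\lambda$ is a joining of $(X_i,\mu_i,T_i)$, $i=1,2,3$, satisfying \thetag{0-3}.
For $a\in L^2(\mu_1)$, $b\in L^2(\mu_2)$ and $c\in L^2(\mu_3)$, we set
$$
\Lambda(a,b,c):=\int a(x_1)b(x_2)c(x_3)\,d\lambda.
$$
By \thetag{0-3}, $|\Lambda(a,b,c)|\le\|a\|\,\|b\|\,\|c\|$.
Moreover, let $(e_p)$, $(e'_q)$, $(e''_s)$ be orthonormal systems in the three spaces.
Then each of the systems $(e'_q\otimes e''_s)$ and $(e_p\otimes e''_s)$ is orthonormal in $L^2(\lambda)$.
Put $\Lambda_{pqs}:=\Lambda(e_p,e'_q,e''_s)$.
The Bessel inequality gives
$$
\sum_{q,s}|\Lambda_{pqs}|^2\le1\ \text{ for each }p,\qquad
\sum_{p,s}|\Lambda_{pqs}|^2\le1\ \text{ for each }q.\tag1-1
$$

\proclaim{Lemma 1.1}
Let $I$ be a finite set and let $a_i\in L^2(\mu_1)$, $b_i\in L^2(\mu_2)$, $c_i\in L^2(\mu_3)$, $i\in I$, be of norm at most $1$.
Let $\eta>0$.
Assume that
\roster
\item"\rom{(i)}" all $a_i$ belong to a subspace of dimension at most $K$,
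\item"\rom{(ii)}" for each $i$, there are at most $D$ indices $j$ with $|\langle c_i,c_j\rangle|>\eta$.
\endroster
Then
$$
\bigg|\frac1{\#I}\sum_{i\in I}\Lambda(a_i,b_i,c_i)\bigg|^2\le\eta+\bigg(\frac{DK}{\#I}\bigg)^{1/2}.
$$
\endproclaim

\demo{Proof}
Choose an orthonormal basis $(e_p)$ in the span of the $a_i$ consisting of eigenvectors of the positive operator $\sum_i\langle\cdot,a_i\rangle a_i$.
It has at most $K$ elements.
Let $\alpha_p>0$ be the eigenvalues and let $a_{ip}:=\langle a_i,e_p\rangle$.
Then
$$
\sum_i\overline{a_{ip}}\,a_{ip'}=\alpha_p\delta_{pp'},\qquad\sum_p\alpha_p=\sum_i\|a_i\|^2\le\#I.
$$
Define $e'_q$, $\beta_q$, $b_{iq}$ in the same way from the vectors $b_i$.
Let $c_{is}$ be the coordinates of $c_i$ in an orthonormal basis $(e''_s)$ of the span of the $c_i$.
We introduce three $I\times I$ matrices:
$$
A_{ij}:=\sum_p\frac{a_{ip}\overline{a_{jp}}}{\sqrt{\alpha_p}},\qquad
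B_{ij}:=\sum_q\frac{b_{iq}\overline{b_{jq}}}{\sqrt{\beta_q}},\qquad
C_{ij}:=\langle c_i,c_j\rangle.
$$
The matrices $A$ and $B$ are the positive square roots of the Gram matrices of $(a_i)$ and $(b_i)$.
Hence
$$
\sum_{i,j}|A_{ij}|^2\le\#I\quad\text{and}\quad\sum_{i,j}|B_{ij}|^2\le\#I.\tag1-2
$$

Let $v_{pqs}:=\sum_ia_{ip}b_{iq}c_{is}$, so that $\sum_i\Lambda(a_i,b_i,c_i)=\sum_{p,q,s}\Lambda_{pqs}v_{pqs}$.
It follows from \thetag{1-1} that
$$
\sum_{p,q,s}\sqrt{\alpha_p\beta_q}\,|\Lambda_{pqs}|^2\le\frac12\sum_{p,q,s}(\alpha_p+\beta_q)|\Lambda_{pqs}|^2\le\#I.
$$
On the other hand, expanding the square we obtain
$$
\sum_{p,q,s}\frac{|v_{pqs}|^2}{\sqrt{\alpha_p\beta_q}}=\sum_{i,j}A_{ij}B_{ij}C_{ij}.
$$
Therefore the Cauchy--Schwarz inequality yields
$$
\bigg|\sum_i\Lambda(a_i,b_i,c_i)\bigg|^2\le\#I\cdot\sum_{i,j}|A_{ij}B_{ij}C_{ij}|.\tag1-3
$$

Write $i\sim j$ if $|C_{ij}|>\eta$; this relation is symmetric.
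By \thetag{1-2}, the pairs $i\not\sim j$ contribute at most $\eta\,\#I$ to the last sum.
To estimate the other pairs, we first note that
$$
A_{ii}^2\le\bigg(\sum_p|a_{ip}|^2\bigg)\bigg(\sum_p\frac{|a_{ip}|^2}{\alpha_p}\bigg)\le\sum_p\frac{|a_{ip}|^2}{\alpha_p},
$$
whence $\sum_iA_{ii}^2\le K$.
Since $A$ is positive semidefinite,
$|A_{ij}|^2\le A_{ii}A_{jj}\le\frac12(A_{ii}^2+A_{jj}^2)$.
Thus $\sum_{i\sim j}|A_{ij}|^2\le DK$ by (ii).
Using \thetag{1-2} and $|C_{ij}|\le1$, we get
$$
\sum_{i\sim j}|A_{ij}B_{ij}C_{ij}|\le(DK\,\#I)^{1/2}.
$$
It remains to substitute the two bounds into \thetag{1-3} and divide by $(\#I)^2$.
\qed
\enddemo

The lemma says nothing about dynamics.
Its point is that $\eta$ does not have to decrease when $I$ grows, so that no rate of mixing will be needed.

\head 2. Preliminaries and notation
\endhead

From now on $T_3$ is mixing of all orders.
This means that for any bounded functions $h_1,\dots,h_k$,
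$$
\int\prod_{s=1}^kh_s\circ T_3^{t_s}\,d\mu_3\to\prod_{s=1}^k\int h_s\,d\mu_3
\quad\text{as }\min_{s\ne s'}|t_s-t_{s'}|\to\infty.
$$
We fix real functions $f,g,h$ on $X_1,X_2,X_3$ respectively, bounded by $1$ in absolute value, with $\int h\,d\mu_3=0$.
Given $\bar n=(n_1,\dots,n_r)\in\Bbb Z^r$, we set
$$
f_{\bar n}:=\prod_{l=1}^rf\circ T_1^{n_l},\qquad
g_{\bar n}:=\prod_{l=1}^rg\circ T_2^{n_l},\qquad
h_{\bar n}:=\prod_{l=1}^rh\circ T_3^{n_l}.
$$
For $k\in\Bbb Z$, we write $\bar n+k:=(n_1+k,\dots,n_r+k)$.
We call $\bar n$ {\it $R$-separated} if $n_{l+1}-n_l>2R$ for all $l<r$.
For $r=1$ this condition is void.

The next two lemmata supply the hypotheses (ii) and (i) of Lemma~1.1.

\proclaim{Lemma 2.1}
Given $r\ge1$ and $\eta>0$, there are $R$ and $D$ such that for each $R$-separated $\bar n\in\Bbb Z^r$, there are at most $D$ $R$-separated tuples $\bar m\in\Bbb Z^r$ with $|\langle h_{\bar n},h_{\bar m}\rangle|>\eta$.
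\endproclaim

\demo{Proof}
We claim that there is $R\in\Bbb N$ such that
$$
\bigg|\int\prod_{s=1}^{2r}h\circ T_3^{t_s}\,d\mu_3\bigg|\le\eta\tag2-1
$$
whenever one of the $t_s$ is at distance greater than $R$ from all the others.
Otherwise there is a sequence of tuples $(t_s)$ violating \thetag{2-1} in which, say, $t_1$ moves away from all the other entries.
Passing to a subsequence, we may assume that each difference $t_s-t_{s'}$ is either constant or tends to infinity in absolute value.
Group together the indices with constant differences.
By multiple mixing, the integral tends to the product of the integrals over the groups.
The index $1$ forms a group by itself, so this product vanishes, a contradiction.

Now let $\bar n$ and $\bar m$ be $R$-separated and $|\langle h_{\bar n},h_{\bar m}\rangle|>\eta$.
By \thetag{2-1}, each $n_l$ is within distance $R$ of some $m_{\pi(l)}$.
Since $n_{l+1}-n_l>2R$, the map $\pi$ is strictly increasing, and hence it is the identity.
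Thus we can take $D:=(2R+1)^r$.
\qed
\enddemo

Let $\ell$ stand for the normalized Lebesgue measure on $\Bbb T$ and let $U:=U_{T_1}$.
Given a closed subspace $W\subset L^2(\mu_1)$ with $UW=W$, denote by $m_W$ the multiplicity function of the absolutely continuous part of $U\restriction W$.
We set
$$
\dim_UW:=\int m_W\,d\ell.
$$
Let $P_E$ be the spectral projection of $U$ corresponding to a Borel set $E\subset\Bbb T$.
We will use two evident facts:
\roster
\item"---" if $W$ is the cyclic subspace generated by a vector $P_Eu$ then $\dim_UW\le\ell(E)$;
\item"---" if $m_{T_1}\le d$ on $E$ and $W$ is the range of $P_E$ then $\dim_UW\le d$.
\endroster

\proclaim{Lemma 2.2}
Let $\dim_UW<\delta<\infty$ and $0<\epsilon<1$.
Let $\Cal U\subset W$ be a finite set of vectors of norm at most $1$.
Then for each sufficiently large $N$, there is a subspace $V$ of dimension at most $7\delta N/\epsilon$ such that
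$$
\operatorname{dist}(U^ku,V)\le2\epsilon\quad\text{for all }u\in\Cal U\text{ and }0\le k<N.
$$
\endproclaim

\demo{Proof}
By the spectral theorem, we may assume that $W=\bigoplus_jL^2(\Bbb T,\sigma_j)$ and that $U$ is the multiplication by $z$.
The singular part of $\sigma_j$ is carried by an $\ell$-null set.
Hence $\sigma_j$ is carried by a Borel set $E_j$, where $\sum_j\ell(E_j)=\dim_UW$.
We can find $J\in\Bbb N$ and compact sets $C_j\subset E_j$, $j\le J$, such that each $u\in\Cal U$ is within $\epsilon/2$ of a vector
$$
u'=(\phi_11_{C_1},\dots,\phi_J1_{C_J},0,0,\dots)
$$
with continuous $\phi_j$ depending on $u$.
Note that $\|u'\|\le3/2$.

Partition $\Bbb T$ into $Q:=\lceil2\pi N/\epsilon\rceil$ equal arcs.
Let $V$ be spanned by the vectors $1_{\Delta\cap C_j}\in L^2(\sigma_j)$, where $\Delta$ runs over these arcs and $j\le J$.
As $C_j$ is compact, it meets at most $(\ell(C_j)+o(1))Q$ arcs when $N\to\infty$.
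Therefore $\dim V\le\delta Q\le7\delta N/\epsilon$ for large $N$.

If $0\le k<N$ then on each arc $z^k$ differs from its value at the midpoint by at most $\pi N/Q\le\epsilon/2$.
The functions $\phi_j$ differ from their values at the midpoints by $o(1)$ uniformly.
Hence $\operatorname{dist}(U^ku',V)\le3\epsilon/4+o(1)$, uniformly in $k$, and the assertion follows.
\qed
\enddemo

\head 3. Growth of the complexity
\endhead

\proclaim{Proposition 3.1}
Suppose that $\rho:=\Lambda(f,g,h)>0$.
Then for each $r\ge1$, there is $c>0$ such that
$$
K_f(F,\rho/4)\ge c\,(\#F)^r
$$
for every finite set $F\subset\Bbb Z$ of sufficiently large cardinality.
\endproclaim

\demo{Proof}
It suffices to consider even $r$.
Let $N:=\#F$, $\epsilon:=\rho/4$ and $K:=K_f(F,\epsilon)$.
Take sets $Y_1,\dots,Y_K\subset X_1$ as in the definition of $K_f(F,\epsilon)$, and points $y_k\in Y_k$.
For $n\in F$, we let
$$
\phi_n:=\sum_{k=1}^Kf(T_1^ny_k)\,1_{Y_k}.
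$$
Then $|\phi_n|\le1$ and $\frac1N\sum_{n\in F}\|\phi_n-f\circ T_1^n\|_{L^1}\le2\epsilon$.
Consider the real function
$$
\Phi(x_1,x_2,x_3):=\frac1N\sum_{n\in F}\phi_n(x_1)\,g(T_2^nx_2)\,h(T_3^nx_3).
$$
Since $\lambda$ is invariant, $\int\Phi\,d\lambda\ge\rho-2\epsilon=\rho/2$.
Put $\phi_{\bar n}:=\phi_{n_1}\cdots\phi_{n_r}$.
As $r$ is even, the Jensen inequality gives
$$
\frac1{N^r}\sum_{\bar n\in F^r}\Lambda(\phi_{\bar n},g_{\bar n},h_{\bar n})=\int\Phi^r\,d\lambda\ge(\rho/2)^r.\tag3-1
$$

Let $\theta:=\frac12(\rho/2)^r$ and $\eta:=\theta^2/2$.
Take $R$ and $D$ from Lemma~2.1.
Denote by $I$ the set of $R$-separated tuples in $F^r$.
At most $r^2(4R+1)N^{r-1}$ tuples in $F^r$ have two entries within distance $2R$.
Every other tuple is a permutation of exactly one element of $I$.
Thus $r!\,\#I=N^r(1-O(1/N))$, uniformly in $F$.
The terms of the sum in \thetag{3-1} are bounded by $1$ and do not change under permutations of $\bar n$.
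Hence for large $N$,
$$
\frac1{\#I}\sum_{\bar n\in I}\Lambda(\phi_{\bar n},g_{\bar n},h_{\bar n})\ge\theta.
$$
All the functions $\phi_{\bar n}$ belong to the span of $1_{Y_1},\dots,1_{Y_K}$.
Therefore Lemma~1.1 yields $\theta^2\le\theta^2/2+(DK/\#I)^{1/2}$, that is,
$$
K\ge\frac{\theta^4}{4D}\,\#I\ge\frac{\theta^4}{8D\,r!}\,N^r
$$
for large $N$.
\qed
\enddemo

\head 4. Multiplicity of the Lebesgue component
\endhead

We first put Lemma~1.1 into a spectral form.

\proclaim{Lemma 4.1}
Given $r\ge1$ and $0<\theta<1$, there are $R$ and $\kappa>0$ with the following property.
Let $\Cal N\subset\Bbb Z^r$ be a finite non-empty set of $R$-separated tuples with $n_1=0$.
Let $W$ be a closed subspace with $UW=W$ and $\dim_UW<\kappa\,\#\Cal N$.
Then
$$
\bigg|\frac1{\#\Cal N}\sum_{\bar n\in\Cal N}\Lambda(u_{\bar n},g_{\bar n},h_{\bar n})\bigg|\le\theta
$$
for any vectors $u_{\bar n}\in W$ of norm at most $1$.
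\endproclaim

\demo{Proof}
Let $\epsilon:=\theta/4$ and $\eta:=\theta^2/8$.
Take $R$ and $D$ from Lemma~2.1 and define $\kappa$ by $(7D\kappa/\epsilon)^{1/2}=\theta^2/8$.
Apply Lemma~2.2 with $\delta:=\kappa\,\#\Cal N$ to the vectors $u_{\bar n}$, and fix a corresponding $N$ and $V$.

Let $I:=\Cal N\times\{0,\dots,N-1\}$.
For $i=(\bar n,k)\in I$, let $a_i$ be the orthogonal projection of $U^ku_{\bar n}$ onto $V$, and let $b_i:=g_{\bar n+k}$, $c_i:=h_{\bar n+k}$.
By the invariance of $\lambda$,
$$
\Lambda(U^ku_{\bar n},b_i,c_i)=\Lambda(u_{\bar n},g_{\bar n},h_{\bar n}).
$$
Hence $\Lambda(a_i,b_i,c_i)$ differs from $\Lambda(u_{\bar n},g_{\bar n},h_{\bar n})$ by at most $2\epsilon=\theta/2$.
Since $n_1=0$, the $R$-separated tuples $\bar n+k$, $(\bar n,k)\in I$, are pairwise different.
So condition (ii) of Lemma~1.1 is satisfied.
As $\dim V/\#I\le7\kappa/\epsilon$, that lemma gives
$$
\bigg|\frac1{\#I}\sum_{i\in I}\Lambda(a_i,b_i,c_i)\bigg|^2\le\frac{\theta^2}8+\frac{\theta^2}8=\bigg(\frac\theta2\bigg)^2.
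$$
Adding the two errors we obtain the claim.
\qed
\enddemo

\proclaim{Proposition 4.2}
Suppose that $\lambda$ is ergodic and $\Lambda(f,g,h)\ne0$.
Then $m_{T_1}=\infty$ almost everywhere with respect to $\ell$.
\endproclaim

\demo{Proof}
Define a complex Borel measure $\tau$ on $\Bbb T$ by $\tau(E):=\Lambda(P_Ef,g,h)$.
Then
$$
\int z^k\,d\tau=\Lambda(U^kf,g,h)\quad\text{for all }k\in\Bbb Z.
$$
In particular, $\tau\ne0$.
If $\ell(E)=0$, we apply Lemma~4.1 with $r=1$, $\Cal N=\{0\}$ and an arbitrary $\theta$ to the cyclic subspace generated by $P_Ef$.
This gives $\tau(E)=0$.
Thus $\tau\ll\ell$.

Now fix $d\in\Bbb N$ and a Borel set $E$ on which $m_{T_1}\le d$.
We have to prove that $\ell(E)=0$.
Fix $r\ge2$ and $\bar j=(j_1,\dots,j_r)\in\Bbb Z^r$.
We set
$$
\Cal N_N:=\{\bar n\in\Bbb Z^r\mid n_1=0,\ (2l-3)N\le n_l<(2l-2)N\text{ for }l=2,\dots,r\}.
$$
Then $\#\Cal N_N=N^{r-1}$, and the tuples in $\Cal N_N$ are $R$-separated as soon as $N>2R$.
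Define complex measures on $\Bbb T$ by
$$
\nu_N(S):=\frac1{N^{r-1}}\sum_{\bar n\in\Cal N_N}\Lambda(P_Sf_{\bar n+\bar j},g_{\bar n},h_{\bar n}),
\qquad
\nu:=(z^{j_1}\tau)*\cdots*(z^{j_r}\tau).
$$
Each functional $\Lambda(\cdot,g_{\bar n},h_{\bar n})$ has norm at most $1$.
Hence the total variation of $\nu_N$ is at most $1$.
Let us show the following claims:
\roster
\item"(i)" $\int\phi\,d\nu_N\to\int\phi\,d\nu$ for each continuous function $\phi$ on $\Bbb T$;
\item"(ii)" for each $0<\theta<1$, there is $\kappa>0$ such that for all large $N$, we have $|\nu_N|(S)\le4\theta$ whenever $\ell(S)<\kappa$;
\item"(iii)" $\nu_N(E)\to0$.
\endroster

To prove (i), it suffices to take $\phi(z)=z^k$.
Let $\widetilde T:=T_1\times T_2\times T_3$ and $G_l:=(U^{k+j_l}f)\otimes g\otimes h$.
Then
$$
\int z^k\,d\nu_N=\int G_1\prod_{l=2}^r\bigg(\frac1N\sum_{n=(2l-3)N}^{(2l-2)N-1}G_l\circ\widetilde T^n\bigg)\,d\lambda.
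$$
The factors are bounded by $1$.
By the mean ergodic theorem, the $l$-th average converges in $L^2(\lambda)$ to the constant $\int G_l\,d\lambda=\int z^{k+j_l}\,d\tau$.
Therefore the integral tends to $\prod_{l=1}^r\int z^{k+j_l}\,d\tau=\int z^k\,d\nu$.

Next, take $R$ and $\kappa$ from Lemma~4.1 and let $N>2R$.
If $\ell(S)<\kappa$, we apply that lemma to a single tuple $\bar n\in\Cal N_N$ and to the cyclic subspace generated by $P_Sf_{\bar n+\bar j}$.
It shows that each term in the definition of $\nu_N(S)$ is at most $\theta$ in absolute value.
The same holds for all Borel subsets of $S$, and (ii) follows.

For (iii), we apply Lemma~4.1 to the whole set $\Cal N_N$ and to the range $W$ of $P_E$.
This is possible for large $N$ because $\dim_UW\le d<\kappa N^{r-1}$.
Thus $|\nu_N(E)|\le\theta$ for large $N$, and $\theta$ is arbitrary.

We now deduce that $\nu(E)=0$.
Take $\theta$ and $\kappa$ as in (ii).
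Since $\nu\ll\ell$, the Luzin theorem provides a continuous $\phi:\Bbb T\to[0,1]$ which equals $1_E$ outside a set $S$ with $\ell(S)<\kappa$ and $|\nu|(S)<\theta$.
By (i)--(iii),
$$
|\nu(E)|\le\theta+\lim_{N\to\infty}\bigg|\int\phi\,d\nu_N\bigg|
\le\theta+\limsup_{N\to\infty}\big(|\nu_N(E)|+|\nu_N|(S)\big)\le5\theta.
$$
Hence $\nu(E)=0$.
In other words,
$$
\int_{\Bbb T^r}1_E(z_1\cdots z_r)\,z_1^{j_1}\cdots z_r^{j_r}\,d\tau(z_1)\cdots d\tau(z_r)=0.
$$
This holds for every $\bar j\in\Bbb Z^r$.
A measure on $\Bbb T^r$ is determined by its Fourier coefficients, so the measure $1_E(z_1\cdots z_r)\,\tau^{\otimes r}$ vanishes.
Taking its total variation we obtain
$$
|\tau|^{*r}(E)=0\quad\text{for every }r\ge2.\tag4-1
$$

Finally, let $w:=\min(1,d|\tau|/d\ell)$.
The function $w*w$ is continuous, non-negative and not identically zero.
Hence it is positive on an open arc.
It follows that $w^{*r}$ is positive on the whole circle when $r$ is even and large enough.
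Since $|\tau|^{*r}\ge w^{*r}\ell$, we deduce from \thetag{4-1} that $\ell(E)=0$.
\qed
\enddemo

\head 5. Proof of the main result (Theorem 0.1)
\endhead

\demo{Proof of Theorem 0.1}
By \cite{OA1}, $T_3$ is mixing of all orders.
Suppose that $\lambda\ne\lambda_{12}\times\mu_3$.
The transformations $T_1\times T_3$ and $T_2\times T_3$ are ergodic.
Hence almost every ergodic component of $\lambda$ is a joining which satisfies \thetag{0-3}.
If almost every component were the product of its first two-dimensional marginal with $\mu_3$ then the same would be true for $\lambda$.
We may therefore assume that $\lambda$ is ergodic.

There exist bounded real functions $f,g,h$ with
$$
\int h\,d\mu_3=0\quad\text{and}\quad\Lambda(f,g,h)\ne0,
$$
for otherwise $\lambda$ and $\lambda_{12}\times\mu_3$ would agree on all rectangles.
After a rescaling, these functions are bounded by $1$.
By Proposition~4.2, $T_1$ has a countable Lebesgue component.
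Thus (A) fails.

Suppose that (B) holds.
The functional $\Lambda(\cdot,g,h)$ is continuous on $L^2(\mu_1)$ and non-zero.
Hence we can choose $f$ to be of polynomial complexity.
This property survives multiplication by a real constant, so we may assume that $|f|\le1$ and $\rho:=\Lambda(f,g,h)>0$.
There are $d$ and finite sets $F_j$ with $\#F_j\to\infty$ and $K_f(F_j,\rho/4)\le(\#F_j)^d$.
This contradicts Proposition~3.1 with $r>d$.
\qed
\enddemo

\demo{Proof of Corollary 0.2}
Suppose that a pairwise independent joining is not the product measure.
Choose a minimal set of coordinates which are not jointly independent.
It has $k\ge3$ elements.
We can number them $1,\dots,k$ so that the first transformation satisfies (A) or (B).
By the minimality, any $k-1$ of these coordinates are independent.
Hence the block of coordinates $3,\dots,k$ carries the product measure, and it is independent of the first coordinate and of the second one.
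The product of the transformations in this block is mixing.
By Theorem~0.1, the block is independent of the first two coordinates taken together.
Since these two are independent of each other, all $k$ coordinates are independent, a contradiction.
\qed
\enddemo

\demo{Proof of Corollary 0.3}
The time-one map $T:=\varphi_1$ is mixing, and every self-joining of the flow is a self-joining of $T$.
So it suffices to verify (B) for $T$.
Let $f$ be a real Lipschitz function and $\epsilon>0$.
There is $c>0$ such that $|f(T^nx)-f(T^nx')|\le\epsilon$ for all $0\le n<N$ whenever $x$ and $x'$ are within distance $cN^{-k}$.
If the manifold has dimension $p$ then it can be partitioned into $O(N^{kp})$ sets of such diameter.
Hence $f$ has polynomial complexity.
Since the Lipschitz functions are dense in $L^2$, (B) holds.

The derivatives of unipotent flows, nilflows and linear flows grow polynomially.
It remains to check that polynomial growth survives a time change $\psi_t(x)=\varphi_{s(x,t)}(x)$, where
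$$
\int_0^{s(x,t)}a(\varphi_ux)\,du=t
$$
for a positive $C^1$ function $a$.
We have $|s(x,t)|\le|t|/\min a$ and
$$
d_xs=-\frac1{a(\psi_tx)}\int_0^{s(x,t)}d_x(a\circ\varphi_u)\,du.
$$
Thus $\|d_xs\|$ grows at most polynomially in $t$, and so does $\|D\psi_t\|$.
\qed
\enddemo

\remark{Remark \rom{5.1}}
Given a compact Abelian group, consider the Haar measure on the set of triples with $x_1+x_2+x_3=0$.
It is pairwise independent and it is not the product measure.
This gives four examples which indicate the limits of the method.
\roster
\item"(a)" The measure is a self-joining of the Bernoulli shift on $(\Bbb Z/2\Bbb Z)^{\Bbb Z}$.
So some restriction on $T_1$ is necessary in Theorem~0.1.
\item"(b)" It is a joining of the circle rotations by $\alpha$, $\beta$ and $-\alpha-\beta$, which satisfy both (A) and (B).
So the mixing of $T_3$ cannot be replaced with ergodicity.
\item"(c)" It is a self-joining of the action of the multiplicative group $\Bbb Q^*$ on the dual of $\Bbb Q$.
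This action is mixing, and its Koopman representation on the orthocomplement to the constants is one copy of the regular representation.
The action is not mixing of all orders.
Thus the analogue of \thetag{0-2} for mixing actions of general Abelian groups has a negative answer, and the appeal to multiple mixing is essential.
\item"(d)" It is a self-joining of the $\Bbb Z^2$-action generated by the multiplications by $2$ and $3$ on the dual of $\Bbb Z[1/6]$.
This action has zero entropy and is mixing of all orders \cite{SW}.
The proof of Proposition~3.1 works equally well for $\Bbb Z^2$.
Hence the passage from polynomial complexity to zero entropy in \thetag{0-1} requires an argument specific to $\Bbb Z$.
\endroster
\endremark

\Refs
\widestnumber\key{AFRU}

\ref\key AFRU
\by A. Avila, G. Forni, D. Ravotti and C. Ulcigrai
\paper Mixing for smooth time-changes of general nilflows
\jour Adv. Math. \vol 385 \yr 2021
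\endref

\ref\key Da
\by A. I. Danilenko
\paper A survey on spectral multiplicities of ergodic actions
\jour Ergodic Theory Dynam. Systems \vol 33 \yr 2013 \pages 81--117
\endref

\ref\key DaR
\by A. I. Danilenko and V. V. Ryzhikov
\paper Spectral multiplicities for infinite measure preserving transformations
\paperinfo arXiv:0905.3486
\endref

\ref\key Fa
\by B. Fayad
\paper Analytic mixing reparametrizations of irrational flows
\jour Ergodic Theory Dynam. Systems \vol 22 \yr 2002 \pages 437--468
\endref

\ref\key FK
\by G. Forni and A. Kanigowski
\paper Multiple mixing and disjointness for time changes of bounded-type Heisenberg nilflows
\jour J. \'Ec. polytech. Math. \vol 7 \yr 2020 \pages 63--91
\endref

\ref\key Ho
\by B. Host
\paper Mixing of all orders and pairwise independent joinings of systems with singular spectrum
\jour Israel J. Math. \vol 76 \yr 1991 \pages 289--298
\endref

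\ref\key dJR
\by A. del Junco and D. Rudolph
\paper On ergodic actions whose self-joinings are graphs
\jour Ergodic Theory Dynam. Systems \vol 7 \yr 1987 \pages 531--557
\endref

\ref\key KT
\by A. Katok and J.-P. Thouvenot
\paper Slow entropy type invariants and smooth realization of commuting measure-preserving transformations
\jour Ann. Inst. H. Poincar\'e Probab. Statist. \vol 33 \yr 1997 \pages 323--338
\endref

\ref\key OA1
\by OpenAI
\paper Rokhlin's multiple-mixing problem for one transformation
\paperinfo preprint, github.com/openai/math \yr 2026
\endref

\ref\key OA2
\by OpenAI
\paper A smooth three-torus diffeomorphism with simple Lebesgue spectrum
\paperinfo preprint, github.com/openai/math \yr 2026
\endref

\ref\key Ra
\by M. Ratner
\paper Horocycle flows, joinings and rigidity of products
\jour Ann. of Math. \vol 118 \yr 1983 \pages 277--313
\endref

\ref\key Ry1
\by V. V. Ryzhikov
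\paper Joinings and multiple mixing of finite rank actions
\jour Funct. Anal. Appl. \vol 27 \yr 1993 \pages 128--140
\endref

\ref\key Ry2
\by V. V. Ryzhikov
\paper Polymorphisms, joinings, and the tensor simplicity of dynamical systems
\jour Funct. Anal. Appl. \vol 31 \yr 1997 \pages 109--118
\endref

\ref\key SW
\by K. Schmidt and T. Ward
\paper Mixing automorphisms of compact groups and a theorem of Schlickewei
\jour Invent. Math. \vol 111 \yr 1993 \pages 69--76
\endref

\endRefs
\enddocument
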